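\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\p}{\partial}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Convergence of formal maps]{On the convergence of formal maps along bracket-generating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hwang's conjecture that a general member of a bracket-generating family of rational curves satisfies the formal principle with convergence. The result holds for compact subvarieties of any dimension and for arbitrary formal maps. Special members can fail to have this property, which answers a question of Mok.
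\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the question of when a formal isomorphism between neighborhoods of compact complex submanifolds has to converge. M.~Commichau and H.~Grauert \cite{CG} and A.~Hirschowitz \cite{Hi} proved convergence under positivity assumptions. Their results apply to smooth rational curves with ample normal bundle. For rational curves with semipositive normal bundle, J.-M.~Hwang \cite[Conjecture~1.10]{H24} conjectured that convergence holds for a general member of every bracket-generating family, and proved this for families of Goursat type using Cartan connections.

The strongest result known to us is due to J.~Hong and J.-M.~Hwang \cite[Theorem~1.8]{HH} and rests on a generalized Tanaka prolongation. It covers bracket-generating families of compact submanifolds for which two associated Gauss maps are generically immersive. For rational curves, this hypothesis forces the normal bundle to be of the form $\cO(1)^{\oplus p}\oplus\cO^{\oplus q}$. Here we prove the conjecture in full. We need no nondegeneracy hypothesis, the members may be singular and of any dimension, and the formal maps need not be invertible.

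Some hypothesis on the embedding is necessary. A submanifold $A\times\{0\}$ of $X\times\C$ always has divergent formal automorphisms, and V.~I.~Arnold \cite{Arn} found elliptic curves in surfaces whose neighborhoods are formally isomorphic but not biholomorphic.

Let us give the definitions needed for the statements. All manifolds are complex and second countable. If $A$ is a compact analytic subset of a manifold $X$ with ideal sheaf $\mathcal I$, we write $(A/X)_k$ for the subspace defined by $\mathcal I^{k+1}$. A {\em formal map along $A$} into a manifold $Y$ is a compatible sequence of holomorphic maps $(A/X)_k\to Y$. It {\em converges} if it is induced by a holomorphic map on a neighborhood of $A$. A {\em formal isomorphism} is a compatible sequence of isomorphisms $(A/X)_k\to(A'/X')_k$. Following \cite{H24}, we say that $A\subset X$ satisfies the {\em formal principle with convergence} if every formal isomorphism onto any $A'\subset X'$ converges. The resulting map is then a biholomorphism between neighborhoods of $A$ and $A'$.

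A {\em covering family} is a pair of holomorphic maps of connected manifolds
$$K\stackrel{\rho}{\longleftarrow}U\stackrel{\mu}{\longrightarrow}X,$$
where $\rho$ is a proper submersion with connected fibers $U_t$, $t\in K$, and $\mu$ is submersive at some point. Its {\em members} are the sets $A_t:=\mu(U_t)$. The family is {\em free} if $\mu$ is submersive everywhere and embeds every $U_t$.

\begin{Def}\label{regular}
For $u\in U$, let $\fg(u)\subset T_uU$ be spanned by the values at $u$ of the germs of holomorphic vector fields annihilated by $d\rho$ or by $d\mu$, and of all their iterated brackets. The {\em orbit codimension} $d$ of the family is the minimum over $u$ of the codimension of $\fg(u)$. The family is {\em bracket-generating} if $d=0$. A point $u$ is {\em regular} if $\mu$ is submersive at $u$ and $\fg(u)$ has codimension $d$. A member $A_t$ is {\em regular} if $U_t$ contains a regular point.
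\end{Def}

The members that are not regular form a proper analytic subset of $K$ (Lemma~\ref{generic}). Our main result is the following.

\begin{Thm}\label{main}
Let $A$ be a regular member of a bracket-generating covering family in $X$. Then every formal map along $A$, into any manifold, converges. In particular, $A\subset X$ satisfies the formal principle with convergence.
\end{Thm}

In Hwang's conjecture, $K$ is a connected open set in the space of smooth rational curves in $X$ with semipositive normal bundle $N$. Thus $T_tK=H^0(A_t,N)$. If $N^+\subset N$ is the sum of the summands of positive degree, the subspaces $H^0(A_t,N^+)$ define a distribution $\cD$ on a dense open subset of $K$.

\begin{Cor}[Hwang's conjecture]\label{hwang}
If $\cD$ is bracket-generating, then all members of $K$ outside a proper analytic subset satisfy the formal principle with convergence.
\end{Cor}

In the following case there are no exceptional members.

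\begin{Cor}\label{homog-space}
Let $X$ be homogeneous under a connected complex Lie group, and assume that the isotropy algebra is a maximal subalgebra. (For instance, $X$ may be any rational homogeneous manifold of Picard number one.) Then every formal map along a connected compact submanifold $A\subset X$ of positive dimension converges.
\end{Cor}

Hong and Hwang \cite[\S1]{HH} ask under what conditions a general member of a free family satisfies the formal principle with convergence. Our second result gives a necessary and sufficient condition. We write $\aut(X,A)$ for the Lie algebra of germs along $A$ of holomorphic vector fields on $X$, not necessarily tangent to $A$.

\begin{Thm}\label{criterion}
For a regular member $A$ of a free family in $X$, these conditions are equivalent:
\begin{enumerate}
\item[(i)] $A\subset X$ satisfies the formal principle with convergence;
\item[(ii)] every formal automorphism of $A\subset X$ converges;
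\item[(iii)] $\aut(X,A)$ is finite-dimensional;
\item[(iv)] the family is bracket-generating, or $\aut(X,A)=0$.
\end{enumerate}
\end{Thm}

We also obtain a counterpart, for neighborhoods, of D.~Zaitsev's theorem \cite{Z} on locally homogeneous CR-manifolds.

\begin{Thm}\label{homogeneity}
Let $A=A_{t_0}$ be a regular member of a free family which is the universal family over a smooth open subset $K$ of the Douady space of $X$. These conditions are equivalent:
\begin{enumerate}
\item[(i)] for each $k$, the set $\{t\in K:(A_t/X)_k\cong(A/X)_k\}$ is not of measure zero;
\item[(ii)] $A_t\subset X$ is formally isomorphic to $A\subset X$ for all $t$ near $t_0$;
\item[(iii)] the germs $(X,A_t)$ and $(X,A)$ are biholomorphic for all $t$ near $t_0$;
\item[(iv)] the natural map $\aut(X,A)\to H^0(A,N)$ is surjective.
\end{enumerate}
\end{Thm}

A family of rational curves is of {\em Goursat type} if $\cD$ and its successive derived distributions have generic ranks $2,3,\dots,\dim K$. N.~Mok asked whether such a family can have a member violating the formal principle with convergence, see \cite[\S1]{H24}. It can, so regularity cannot be dropped from Theorem~\ref{main}.

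\begin{Thm}\label{example}
There is a family of rational curves of Goursat type in a four-dimensional manifold, one of whose members does not satisfy the formal principle with convergence.
\end{Thm}

The plan of our proofs comes from \cite{Z}. There a CR-manifold is decomposed along its orbits near a point in general position, and maps are parametrized by finite jets along the orbits. The problem is thereby reduced to finding analytic sections of a finite-dimensional set of admissible jets. The underlying technique of parametrization along Segre sets, including its combination with Artin's theorem, was developed in \cite{Z97,BER,BRZ}.

In our setting $U$ takes the place of the complexified CR-manifold, the members replace the Segre varieties, and $d=0$ corresponds to finite type. In CR geometry one needs a nondegeneracy condition to move a jet along a Segre variety. The main observation here is that compactness of the members does this without any such condition (Lemma~\ref{transport}). The use of Douady spaces for the formal principle goes back to \cite{Hi}, and continuation of holomorphic maps along chains of rational curves appears in \cite{HM}. Irregular singular differential equations, on which Theorem~\ref{example} is based, were used to produce divergent CR-equivalences in \cite{KS}.

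Orbits and chains are described in \S\ref{struc}. In \S\ref{tools} we state the results on power series and Douady spaces that we use. The jet parametrization is established in \S\ref{technical}, and the results above are deduced in \S\ref{proofs}.

\section{Structure results for covering families}\label{struc}

\begin{Lem}\label{generic}
The set of $t\in K$ for which $A_t$ is not regular is a proper closed analytic subset of $K$.
\end{Lem}

\begin{proof}
The sheaves of vector fields annihilated by $d\rho$ and by $d\mu$ are coherent. Locally, $\fg(u)$ is spanned by the iterated brackets of finitely many generators of these sheaves. The nonregular points are therefore described by the vanishing of minors, and form a proper analytic subset $S\subset U$. Take a connected chart $K'\times B\subset U$ in which $\rho$ is the projection onto $K'$. Since $U_t$ is connected, for $t\in K'$ we have $U_t\subset S$ if and only if $(t,y)\in S$ for all $y\in B$. These are analytic conditions on $t$, and they do not hold for all $t$.
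\end{proof}

Fix a regular point $u_0$, and write $0:=\rho(u_0)$, $x_0:=\mu(u_0)$ and $A:=A_0$. Near $u_0$ the spaces $\fg(u)$ form an involutive distribution of codimension $d$ containing $\ker d\rho$ and $\ker d\mu$. By the Frobenius theorem there are germs of submersions $\beta\colon(K,0)\to(\C^d,0)$ and $b\colon(X,x_0)\to(\C^d,0)$ such that, near $u_0$,
\begin{equation}\label{integrals}
\beta\circ\rho=b\circ\mu,\qquad \fg=\ker d(b\circ\mu).
\end{equation}
Suppose that $\mu$ embeds $U_0$. Then $b$ is constant on $A_t\cap O$ for a small neighborhood $O$ of $x_0$ and all $t$ near $0$. Hence families that are bracket-generating in the sense of \cite[Definition~1.6]{HH} have $d=0$.

\begin{Lem}\label{descent}
Assume that the family is free. Let $G$ be a holomorphic map from a neighborhood of $U_0$ into a manifold, which factors through $\mu$ near $u_0$. Then $G=h\circ\mu$ near $U_0$ for a holomorphic map $h$ defined near $A$.
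\end{Lem}

\begin{proof}
By the identity theorem, $dG$ vanishes on $\ker d\mu$ near all of $U_0$. So for each $u\in U_0$ there is a unique germ $h_u$ at $\mu(u)$ with $G=h_u\circ\mu$ near $u$. By uniqueness, a representative of $h_u$ induces $h_{u'}$ for $u'\in U_0$ close to $u$. Since $\mu\colon U_0\to A$ is a homeomorphism, these germs define a holomorphic map near $A$.
\end{proof}

For the rest of this section and in \S\ref{technical}, we assume that {\em the family is bracket-generating or free}. In the free case we apply Lemma~\ref{descent} to $\beta\circ\rho$. After shrinking $K$ around $0$ and $X$ around $A$, we may then assume that $b\colon X\to\C^d$ is a submersion defined on all of $X$, and that $\beta\circ\rho=b\circ\mu$ on all of $U$. In particular, $b$ vanishes on $A$. If $d=0$, all this holds trivially.

We choose coordinates $(z,b)\in\C^n\times\C^d$ on $X$ centered at $x_0$, coordinates $t=(t',b)$ on $K$ centered at $0$ with $\beta(t)=b$, and coordinates $(t,y)$, $y\in\C^m$, on $U$ centered at $u_0$. The next lemma adapts a construction with Segre sets from \cite{BER,BRZ}. Its first step is the argument of \cite{Kr}.

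\begin{Lem}\label{chains}
There exist holomorphic germs
$$p_0,\dots,p_q\colon(\C\times\C^n\times\C^d,0)\to(U,u_0)$$
in variables $(\tau,\xi,b)$, and a holomorphic germ $\delta(\tau,b)$ with $\delta(\tau,0)\not\equiv0$, such that:
\begin{enumerate}
\item[(i)] $\mu\circ p_0=(0,b)$ and $\mu\circ p_q=(\delta(\tau,b)^2\xi,b)$;
\item[(ii)] for each $i\ge1$, either $\rho\circ p_i=\rho\circ p_{i-1}$ or $\mu\circ p_i=\mu\circ p_{i-1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal V$ be the union of a frame of $\ker d\rho$ and a frame of $\ker d\mu$ near $u_0$, and let $L$ be the germ at $u_0$ of $\{b\circ\mu=0\}$. Among all finite sequences $V_1,\dots,V_l$ in $\mathcal V$, choose one for which the germ
$$P(w):=\exp(w_lV_l)\circ\dots\circ\exp(w_1V_1)(u_0),\qquad P\colon(\C^l,0)\to L,$$
has the largest generic rank, say $e$. Appending a field $V\in\mathcal V$ does not raise this rank. Hence $V(P(w))$ lies in the image of $dP(w)$ at all small $w$ where $P$ has rank $e$. Near such a $w$, the image of $P$ is an $e$-dimensional submanifold to which all fields of $\mathcal V$, and thus all their brackets, are tangent. By \eqref{integrals}, $e=\dim L$. Choose $a\in\C^l$ such that $P$ has rank $\dim L$ at $\tau a$ for all small $\tau\ne0$.

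Put $q:=2l$ and extend the sequence to $V_1,\dots,V_l,V_l,\dots,V_1$, relabeled $V_1,\dots,V_q$. Take a holomorphic germ $u(b)$ with $u(0)=u_0$ and $\mu(u(b))=(0,b)$. For $w\in\C^q$ set
$$P_0(w,b):=u(b),\qquad P_i(w,b):=\exp(w_iV_i)(P_{i-1}(w,b)).$$
By \eqref{integrals}, we can write $\mu\circ P_q=(v(w,b),b)$. Along the line
$$c(\tau):=\tau(a_1,\dots,a_l,-a_l,\dots,-a_1)$$
we have $P_q(c(\tau),b)=u(b)$, so $v(c(\tau),b)=0$. With the last $l$ variables frozen, $P_q(\cdot,0)$ is $P$ followed by a local biholomorphism of $L$. Moreover, $\mu$ maps $L$ submersively to $\{b=0\}$. Therefore $\p_wv(c(\tau),0)$ has rank $n$ for small $\tau\ne0$.

Choose an $n\times n$ submatrix $M(\tau,b)$ of $\p_wv(c(\tau),b)$ whose determinant $\delta$ satisfies $\delta(\tau,0)\not\equiv0$, and let $M^*$ be its adjugate. Identify $\C^n$ with the corresponding coordinate subspace of $\C^q$. For $\zeta\in\C^n$, Taylor's formula gives
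$$v(c(\tau)+\delta\zeta,b)=\delta M\zeta+\delta^2E=\delta M(\zeta+M^*E),$$
where $E(\tau,\zeta,b)=O(|\zeta|^2)$ is holomorphic. By the implicit function theorem, the equation $\zeta+M^*E=M^*\xi$ has a holomorphic solution $\zeta(\tau,\xi,b)$ vanishing at the origin. For this solution $v=\delta^2\xi$. The germs $p_i:=P_i(c(\tau)+\delta\zeta,b)$ satisfy (i) and (ii).
\end{proof}

\section{Formal power series and Douady spaces}\label{tools}

We use two classical theorems on power series. The first is due to M.~Artin \cite{Art}.

\begin{Thm}\label{artin}
Let $P(x,\Lambda)$ be a finite system of holomorphic germs at $(0,\Lambda_0)$, and let $\Lambda(x)$ be a formal solution of $P(x,\Lambda(x))=0$ with $\Lambda(0)=\Lambda_0$. Then there are convergent solutions agreeing with $\Lambda(x)$ to any prescribed order.
\end{Thm}

It has the following well-known consequence.

\begin{Cor}\label{isolated}
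If, in addition, the equation $\p_\Lambda P(x,\Lambda(x))\,\eta(x)=0$ has no nonzero formal solution $\eta$, then $\Lambda(x)$ converges.
\end{Cor}

\begin{proof}
Write $P(x,\Lambda')-P(x,\Lambda)=M(x,\Lambda,\Lambda')(\Lambda'-\Lambda)$ with $M(x,\Lambda,\Lambda)=\p_\Lambda P(x,\Lambda)$. The matrix $M(x,\Lambda(x),\Lambda(x))$ has a nonzero minor whose size is the number of unknowns. The same minor of $M(x,\Lambda(x),\Lambda'(x))$ is nonzero if $\Lambda'(x)$ is a convergent solution agreeing with $\Lambda(x)$ to high order. Then $\Lambda'(x)=\Lambda(x)$.
\end{proof}

For the second theorem, see P.~Eakin and G.~Harris \cite{EH}.

\begin{Thm}\label{eh}
Let $v\colon(\C^a,0)\to(\C^e,0)$ be a holomorphic germ of generic rank $e$. If $f$ is a formal power series and $f\circ v$ converges, then $f$ converges.
\end{Thm}

Next we recall the theorem of A.~Douady \cite{D}. Its last assertion is due to A.~Fujiki \cite{F}.

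\begin{Thm}\label{douady}
For a complex space $Z$, flat proper families of subspaces of $Z$, over arbitrary and possibly nonreduced bases, are classified by a complex space, the Douady space of $Z$. For a compact complex space $B$, families of holomorphic maps $B\to Z$ are classified by an open subspace $\Hom(B,Z)$ of the Douady space of $B\times Z$. These spaces are second countable if $Z$ is.
\end{Thm}

Let $f\colon U_0\to Z$ be a holomorphic map into a manifold. Denote by $(D,o)$ the germ of the Douady space of $U\times Z$ at the graph of $f$. Consider a flat deformation $\Gamma\subset T\times U\times Z$ of this graph over a germ $T$. The central fiber is a connected compact manifold, so all holomorphic functions on $\Gamma$ come from $T$. Hence the map $\Gamma\to K$ factors through a map $T\to K$. The induced map $\Gamma\to T\times_KU$ of flat proper $T$-spaces is an isomorphism on the central fibers, and is therefore an isomorphism. Thus $\Gamma$ is a graph.

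It follows that there are holomorphic maps
$$\pi\colon(D,o)\to(K,0),\qquad F\colon D\times_KU\to Z$$
with this universal property: for every germ $T$ over $(K,0)$, every map $T\times_KU\to Z$ extending $f$ is the pullback of $F$ by a unique map $T\to D$ over $K$.

We embed $(D,o)$ in an affine space and fix coordinates on $Z$ near $f(u_0)$. Near $(o,u_0)$ we can write $F=F(\sigma,y)$ with $\sigma\in D$. We extend this germ and $\pi$ holomorphically in $\sigma$ to the ambient affine space. The symbol $\p_y^{\le r}$ denotes the collection of $y$-derivatives of order at most $r$.

\begin{Lem}\label{rigid}
There exist an integer $r$ and a holomorphic germ $R$ at $(0,0,\p_y^{\le r}f(0))$ with the following property. Let $g$ be a formal map along $U_0\times\{0\}\subset U\times\C^p$ into $Z$ which extends $f$, where $p\ge0$. Then $g$ is the pullback of $F$ by a formal map $\sigma(t,s)$ into $D$, $s\in\C^p$, with $\pi(\sigma(t,s))=t$, and
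\begin{equation}\label{sigma}
\sigma(t,s)=R\big(t,y,\p_y^{\le r}g(t,y,s)\big)
\end{equation}
as formal power series in $(t,y,s)$.
\end{Lem}

\begin{proof}
We obtain $\sigma$ by applying the universal property to the infinitesimal neighborhoods of the origin in $K\times\C^p$. Consider the germ
$$e_r(\sigma,y):=\big(\pi(\sigma),y,\p_y^{\le r}F(\sigma,y)\big)$$
on $(D\times\C^m,(o,0))$. By the universal property, the Zariski tangent vectors annihilated by $d\pi$ and $dy$ correspond bijectively to the sections of $f^*TZ$ over $U_0$. Such a vector is annihilated by $de_r$ precisely when the $r$-jet of the section at $u_0$ vanishes. The space $H^0(U_0,f^*TZ)$ is finite-dimensional and $U_0$ is connected, so $de_r$ is injective for large $r$. Then $e_r$ is an embedding of germs of complex spaces. Hence the coordinate functions of $\sigma$ can be written as $R\circ e_r$ with $R$ holomorphic. Substituting $\sigma(t,s)$ and using $g(t,y,s)=F(\sigma(t,s),y)$, we obtain \eqref{sigma}.
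\end{proof}

\section{Jet parametrization of formal maps}\label{technical}

We keep the assumptions and coordinates of \S\ref{struc}. Fix a formal map $\psi$ along $A$ into a manifold $Y$, and coordinates on $Y$ near $\psi(x_0)$. By a {\em deformation} $\psi_s$ of $\psi$ we mean a formal map along $A\times\{0\}\subset X\times\C^p$ that restricts to $\psi$ for $s=0$. We use the same letters for formal maps and their Taylor series at $x_0$, and put
$$j^k\psi_s:=(\p_z^\alpha\psi_s)_{|\alpha|\le k}.$$
Only derivatives along the fibers of $b$ occur here.

\begin{Lem}\label{transport}
For every $k$ there exist $k'$ and a holomorphic germ $Q_k$ at $(0,0,0,j^{k'}\psi(x_0))$ such that every deformation of $\psi$ satisfies
\begin{equation}\label{reflection}
(j^k\psi_s)(\mu(t,\tilde y))=Q_k\big(t,y,\tilde y,(j^{k'}\psi_s)(\mu(t,y))\big)
\end{equation}
as formal power series in $(t,y,\tilde y,s)$.
\end{Lem}

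\begin{proof}
Let $Z$ be the manifold of pairs consisting of a point $x\in X$ and a $k$-jet at $x$ of a map from the fiber of $b$ through $x$ into $Y$. Derivations map $\mathcal I^{i+1}$ into $\mathcal I^i$, so formal maps along $A$ can be differentiated. The $k$-jet of $\psi_s$ along the fibers of $b$ is thus a formal map into $Z$, defined along all of $A\times\{0\}$. Composing it with $\mu$, we obtain a formal map $g$ along $U_0\times\{0\}$. Its restriction $f$ to $U_0$ depends only on $\psi$. Near $u_0$ we have $g=(\mu,(j^k\psi_s)\circ\mu)$. Lemma~\ref{rigid} gives
$$g(t,\tilde y,s)=F\Big(R\big(t,y,\p_y^{\le r}g(t,y,s)\big),\tilde y\Big).$$
Since $b\circ\mu$ does not depend on $y$, the chain rule expresses $\p_y^{\le r}g$ as a holomorphic function of $t$, $y$ and $(j^{k+r}\psi_s)(\mu(t,y))$. This proves \eqref{reflection} with $k'=k+r$.
\end{proof}

\begin{Pro}\label{param}
There exist an integer $k$ and a holomorphic germ $\Psi(z,b,\Lambda)$ at $(0,0,\Lambda_0)$, where $\Lambda_0:=j^k\psi(x_0)$, such that every deformation of $\psi$ satisfies
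\begin{equation}\label{jetparam}
\psi_s(z,b)=\Psi\big(z,b,j^k\psi_s(0,b)\big)
\end{equation}
as formal power series in $(z,b,s)$.
\end{Pro}

\begin{proof}
Take the chain $p_0,\dots,p_q$ of Lemma~\ref{chains}. For every $i\ge1$ and every $k$, the series $(j^k\psi_s)\circ\mu\circ p_i$ is a holomorphic function of $(\tau,\xi,b)$ and $(j^{k'}\psi_s)\circ\mu\circ p_{i-1}$, for some $k'$. This is trivial if $\mu\circ p_i=\mu\circ p_{i-1}$. Otherwise $p_{i-1}$ and $p_i$ have the same $t$-component, and we substitute $(t,y)=p_{i-1}$ and $(t,\tilde y)=p_i$ in \eqref{reflection}. Starting with $i=q$ and the jet of order zero, we obtain after $q$ steps an integer $k$ and a holomorphic germ $\Theta$ at $(0,0,0,\Lambda_0)$, both independent of the deformation, with
\begin{equation}\label{theta}
\psi_s\big(\delta(\tau,b)^2\xi,b\big)=\Theta\big(\tau,\xi,b,j^k\psi_s(0,b)\big).
\end{equation}

Choose a disc $\Delta\subset\C$ centered at $0$ such that $\delta$ is holomorphic near $\Delta\times\{0\}$ and $\Theta$ is holomorphic near $\Delta\times\{(0,0,\Lambda_0)\}$. Expand both sides of \eqref{theta} in powers of $(\xi,b,s)$. Each coefficient on the left is a polynomial in finitely many derivatives of $\delta$ at $(\tau,0)$. Each coefficient on the right is a finite linear combination of derivatives of $\Theta$ at $(\tau,0,0,\Lambda_0)$. So \eqref{theta} is an identity in $\cO(\Delta)[[\xi,b,s]]$, and we may evaluate it at a point $\tau_0\in\Delta$ with $\delta(\tau_0,0)\ne0$. Substituting $\xi=z/\delta(\tau_0,b)^2$, we obtain \eqref{jetparam} with
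$$\Psi(z,b,\Lambda):=\Theta\big(\tau_0,z/\delta(\tau_0,b)^2,b,\Lambda\big).\qedhere$$
\end{proof}

If $d>0$, the series $\Lambda(b):=j^k\psi(0,b)$ may diverge. We now find analytic equations satisfied by $\Lambda(b)$ whose convergent solutions give maps defined near all of $A$.

\begin{Pro}\label{equations}
Assume that the family is free. There is a finite system $P(b,\Lambda)$ of holomorphic germs at $(0,\Lambda_0)$ with $P(b,\Lambda(b))=0$ and the following properties.
\begin{enumerate}
\item[(i)] Every convergent solution $\Lambda'(b)$ with $\Lambda'(0)=\Lambda_0$ determines a holomorphic map $\psi'$ from a neighborhood of $A$ into $Y$. If $\Lambda'(b)$ and $\Lambda(b)$ agree to order $\ell$, then $\psi'=\psi$ on $(A/X)_\ell$.
\item[(ii)] If, moreover, $\p_\Lambda P(b,\Lambda'(b))\,\eta'(b)=0$ for a convergent $\eta'\ne0$, then $\psi'^*TY$ has a holomorphic section near $A$ with nonzero germ at $x_0$.
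\end{enumerate}
\end{Pro}

\begin{proof}
Apply Lemma~\ref{rigid} with $Z=Y$, $p=0$ and $g=\psi\circ\mu$, and define the holomorphic germs
$$G(t,y,\Lambda):=\Psi(\mu(t,y),\Lambda),\qquad
\Sigma(t,\Lambda):=R\big(t,0,\p_y^{\le r}G(t,0,\Lambda)\big).$$
Recall that $t=(t',b)$. By \eqref{jetparam} we have $G(t,y,\Lambda(b))=g(t,y)$, and then \eqref{sigma} gives $\Sigma(t,\Lambda(b))=\sigma(t)$. Let $H$ be a system of generators of the ideal of $D$. Then $\Lambda=\Lambda(b)$ satisfies
\begin{gather}
H(\Sigma(t,\Lambda))=0,\qquad \pi(\Sigma(t,\Lambda))=t,\label{e1}\\
F(\Sigma(t,\Lambda),y)=G(t,y,\Lambda),\label{e2}\\
\big(\p_z^\alpha\Psi(0,b,\Lambda)\big)_{|\alpha|\le k}=\Lambda.\label{e3}
\end{gather}
Expand the differences of the two sides in powers of $(t',y)$. The coefficients generate an ideal of the Noetherian ring $\C\{b,\Lambda-\Lambda_0\}$. Let $P$ be a finite system of generators of this ideal. A series in $b$ alone with constant term $\Lambda_0$ solves $P=0$ if and only if it solves \eqref{e1}--\eqref{e3}.

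Let $\Lambda'$ be as in (i). By \eqref{e1}, $\sigma'(t):=\Sigma(t,\Lambda'(b))$ is a holomorphic section of $\pi\colon D\to K$. The pullback of $F$ by $\sigma'$ is a holomorphic map defined near $U_0$. By \eqref{e2}, near $u_0$ it is the composition of $\mu$ with $\Psi(z,b,\Lambda'(b))$. By Lemma~\ref{descent} it equals $\psi'\circ\mu$ for a map $\psi'$ defined near $A$.

If $\Lambda'$ and $\Lambda$ agree to order $\ell$, so do $\sigma'$ and $\sigma$. Then $\psi'\circ\mu=\psi\circ\mu$ on $(U_0/U)_\ell$. Near each point of $A$, the submersion $\mu$ has a section sending $A$ into $U_0$. Composing with these sections proves (i).

In (ii), $\Lambda'+\varepsilon\eta'$ solves $P=0$ modulo $\varepsilon^2$. Let $T$ be the double point with coordinate $\varepsilon$. The same construction gives a map $K\times T\to D$ over $K$, and hence a map $U\times T\to Y$, defined near $0$ and $U_0$ respectively. The latter is a holomorphic map from a neighborhood of $U_0$ into $TY$ lifting $\psi'\circ\mu$. By \eqref{e2} and Lemma~\ref{descent}, it descends to a section $W$ of $\psi'^*TY$, given near $x_0$ by
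$$W(z,b)=\p_\Lambda\Psi(z,b,\Lambda'(b))\,\eta'(b).$$
By \eqref{e3}, $j^kW(0,b)=\eta'(b)\ne0$.
\end{proof}

Part (i) and Theorem~\ref{artin} have the following consequence. For formal isomorphisms along general members whose normal sections separate points, it is due to Hwang \cite[Theorem~1.5]{H19}.

\begin{Cor}\label{approx}
Let $A$ be a regular member of a free family and let $\ell\ge0$. Every formal map along $A$ agrees on $(A/X)_\ell$ with a holomorphic map defined near $A$.
\end{Cor}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\psi$ be a formal map along $A=A_0$ into $Y$, and let $u_0\in U_0$ be regular. Since $d=0$, formula \eqref{jetparam} reads $\psi(z)=\Psi(z,\Lambda_0)$. So the Taylor series of $\psi$ at $x_0$ converges.

To pass to the other points of $A$, apply Lemma~\ref{rigid} to $g=\psi\circ\mu$. By \eqref{sigma}, the series $\sigma(t)$ converges. Hence $\psi\circ\mu$ is induced by a holomorphic map $G$ defined near all of $U_0$. As $U$ is connected, the germ of $\mu$ at every point has generic rank $\dim X$. By Theorem~\ref{eh}, the Taylor series of $\psi$ at any $x\in A$ converges to a holomorphic germ $h_x$.

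A representative of $h_x$ satisfies $h_x\circ\mu=G$ on a neighborhood of $U_0\cap\mu^{-1}(x)$. Since $U_0$ is compact, every $x'\in A$ close to $x$ has a preimage $u'\in U_0$ in this neighborhood. Then $h_x\circ\mu=h_{x'}\circ\mu$ near $u'$, so $h_x=h_{x'}$ near $x'$. The germs $h_x$ therefore define a holomorphic map $h$ near $A$. It has the same Taylor series as $\psi$ at every point of $A$. Analytic local rings inject into their completions, so $h=\psi$ on every $(A/X)_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hwang}]
The universal family over $K$ is free, because the normal bundles are globally generated. For $u\in U_t$, the space $d\rho(\ker d_u\mu)$ consists of the sections of $N$ vanishing at $\mu(u)$. These spaces, for any two distinct points of $U_t$, span $H^0(A_t,N^+)$. Hence the submersion $\beta$ in \eqref{integrals} is annihilated by $\cD$, and thus by all brackets of sections of $\cD$. This forces $d=0$. Now apply Theorem~\ref{main} and Lemma~\ref{generic}.
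\end{proof}

\begin{proof}[Proof of Corollary~\ref{homog-space}]
Let $K$ be the group, $U=K\times A$ and $\mu(g,x)=gx$. This family is free. The group permutes its members transitively, so all of them are regular. Take $b$ as in \S\ref{struc}. For $g$ near the identity, $b\circ g$ is holomorphic near $A$, and hence constant on the members close to $A$. Thus $b\circ g\circ\mu$ is annihilated by $\fg$, and $b\circ g$ is a function of $b$ near $x_0$.

It follows that the vector fields of the action project under $b$. Those whose projection vanishes at $0$ form a subalgebra of codimension $d$ containing the isotropy algebra of $x_0$. We have $d<\dim X$, since $b$ vanishes on $A$. By maximality $d=0$, and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Clearly (i) implies (ii). To prove (ii) $\Rightarrow$ (iv), suppose that $d>0$ and $0\ne V\in\aut(X,A)$. Since $A$ is connected, the germ of $V$ at $x_0$ is nonzero. Let $\Phi(x,\lambda)$ be the flow of $V$, let $b_1$ be the first component of $b$, and let $f$ be a divergent series in one variable without constant and linear terms. Then
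$$\psi(x):=\Phi\big(x,f(b_1(x))\big)$$
is a formal map along $A$ which is the identity on $(A/X)_1$. So it is a formal automorphism. If it converged, $\lambda=f(b_1(x))$ would solve the analytic equation $\Phi(x,\lambda)=\psi(x)$ at $x_0$. The $\lambda$-derivative along this solution is $V\circ\psi\ne0$. By Corollary~\ref{isolated}, $f$ would converge, a contradiction.

Next we prove (iv) $\Rightarrow$ (i). By Theorem~\ref{main} we may assume $\aut(X,A)=0$. Let $\psi$ be a formal isomorphism, and take $P$ and $\Lambda(b)$ from Proposition~\ref{equations}. Suppose that $\p_\Lambda P(b,\Lambda(b))\eta(b)=0$ for a formal $\eta\ne0$. Apply Theorem~\ref{artin} to the system $P=0$, $\p_\Lambda P\cdot\eta=0$. We obtain a convergent solution $(\Lambda',\eta')$ with $\eta'\ne0$ and with $\Lambda'$ agreeing with $\Lambda$ to first order. The corresponding map $\psi'$ equals $\psi$ on $(A/X)_1$, so $d\psi'$ is invertible near $A$. Proposition~\ref{equations}~(ii) then gives a nonzero element of $\aut(X,A)$, which is impossible. Thus $\Lambda(b)$ converges by Corollary~\ref{isolated}. Proposition~\ref{equations}~(i) with $\Lambda'=\Lambda$ shows that $\psi$ converges.

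It remains to compare (iii) and (iv). If $d>0$ and $0\ne V\in\aut(X,A)$, the fields $b_1^jV$, $j\ge0$, are linearly independent. So (iii) implies (iv). If $d=0$, apply Proposition~\ref{param} to the identity map, with the flow of $V\in\aut(X,A)$ as a deformation. Differentiating in $s$ gives $V(z)=\p_\Lambda\Psi(z,\Lambda_0)\,j^kV(0)$. Hence $V$ is determined by its $k$-jet at $x_0$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homogeneity}]
Assume (iv), and choose $V_1,\dots,V_e\in\aut(X,A)$ inducing a basis of $H^0(A,N)=T_{t_0}K$. The submanifolds $\exp(\sum s_jV_j)(A)$ define a map $(\C^e,0)\to(K,t_0)$ with invertible differential. This gives (iii). The implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) are clear.

Assume (i) and fix $k\ge1$. We select an analytic family of equivalences as in \cite[\S4]{Z}, with countability in place of semianalyticity. The pairs $(t,h)$ such that $h$ is an embedding and $h(A)=A_t$ form a locally closed analytic subset of $K\times\Hom((A/X)_k,X)$. By Theorem~\ref{douady}, this set is a countable union of manifolds. Its image in $K$ is not of measure zero. By Sard's theorem, one of these manifolds projects submersively to $K$ at some point. So there is a holomorphic family of embeddings $h_t\colon(A/X)_k\to X$ with $h_t(A)=A_t$, for $t$ near some $t_1\in K$.

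Locally, $h:=h_{t_1}$ is the restriction of a biholomorphism. Its differential identifies $TX$ with $h^*TX$ over $(A/X)_{k-1}$, and identifies the normal bundles of $A$ and $A_{t_1}$. For $\nu\in T_{t_1}K=H^0(A_{t_1},N)$, the derivative $\p_\nu h_t$ is a section of $h^*TX$ with normal component $h^*\nu$. Applying $(dh)^{-1}$, we see that
$$H^0\big((A/X)_{k-1},TX\big)\to H^0(A,N)$$
is surjective.

As $k$ varies, the preimages of a given section of $N$ form an inverse system of nonempty finite-dimensional affine spaces. The images in each term stabilize, so the inverse limit is nonempty. Thus the section is induced by a formal vector field along $A$. Regard this field as a formal map into $TX$, and take by Corollary~\ref{approx} a holomorphic map $\psi'$ that agrees with it on $(A/X)_1$. The projection $\chi$ of $\psi'$ to $X$ is the identity on $(A/X)_1$, and hence biholomorphic near $A$. Then $\psi'\circ\chi^{-1}$ is a holomorphic vector field inducing the given section. This proves (iv).
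\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
For $\kappa=0,1$, consider the vector field $v_\kappa:=x^2\p_x+(y+\kappa x)\p_y$ on $\C^2$. Take two copies of $\C^4$, with coordinates $(\zeta,w,x,y)$ and $(\zeta',w',x',y')$. Glue suitable neighborhoods of the closed unit discs of the $\zeta$-axis and the $\zeta'$-axis, near their boundary circles, by
$$\zeta'=\frac1\zeta,\qquad w'=\frac w\zeta,\qquad
(x',y')=\exp(cv_\kappa)(x,y)+(0,c),\qquad c:=\frac{w^2}\zeta.$$
We obtain a manifold $X_\kappa$ containing the rational curve $A=\{w=x=y=0\}$. Since $c$ vanishes to second order along $A$, the normal bundle is $\cO(1)\oplus\cO\oplus\cO$.

Euler's divergent series $f(x)=-\sum_{j\ge1}(j-1)!\,x^j$ satisfies $x^2f'-f=x$. Hence the formal map $(x,y)\mapsto(x,y+f(x))$ conjugates $v_0$ to $v_1$. It also commutes with translations in $y$. Applying it in both charts, and keeping the first two coordinates fixed, we get a divergent formal isomorphism from $A\subset X_0$ to $A\subset X_1$.

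It remains to show that the deformations of $A$ in $X_0$ are of Goursat type. In $X_0$ we have $x'=x/(1-cx)$ and $y'=e^cy+c$. Let $(p,q,r,s)\in\C^4$ be small and put $w=p+q\zeta$. Then $c=c_-+c_+$ with $c_-=p^2/\zeta$ and $c_+=2pq+q^2\zeta$. Split the Laurent series $ce^{-c_-}$ into its part $g_-$ with negative powers of $\zeta$ and the remainder $g_+=2pq-p^2q^2+q^2\zeta$. The formulas
\begin{align*}
w&=p+q\zeta,& x&=\frac r{1+c_+r},& y&=e^{-c_+}(s-g_+),\\
w'&=p\zeta'+q,& x'&=\frac r{1-c_-r},& y'&=e^{c_-}(s+g_-)
\end{align*}
are compatible with the gluing and define a family of rational curves. Their derivatives in the four parameters at the origin form a basis of $H^0(A,N)$, and $H^1(A,N)=0$. So $(p,q,r,s)$ are coordinates on a neighborhood $K$ of $A$ in the Douady space. The bundle $\cO(1)\oplus\cO\oplus\cO$ is rigid, so $\cD$ has rank two on $K$.

At $\zeta'=0$ the curve passes through $(w',x',y')=(q,r,s)$, and at $\zeta=0$ through
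$$(w,x,y)=\Big(p,\ \frac r{1+2pqr},\ e^{-2pq}(s-2pq+p^2q^2)\Big).$$
These two triples of functions are annihilated, respectively, by
$$E_1=\p_p,\qquad E_2=\p_q+2pr^2\p_r+\big(2p(s+1)-6p^2q+2p^3q^2\big)\p_s.$$
Thus $E_1$ and $E_2$ correspond to sections of $N$ having a zero, and so they span $\cD$. Finally,
\begin{align*}
[E_1,E_2]&=2r^2\p_r+\big(2(s+1)-12pq+6p^2q^2\big)\p_s,\\
[E_1,[E_1,E_2]]&=12q(pq-1)\p_s.
\end{align*}
Near the origin, these two fields together with $E_1,E_2$ are linearly independent wherever $qr\ne0$. The generic ranks are therefore $2,3,4$, as required.
\end{proof}

\end{document}
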